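\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathsf m}
\newcommand{\I}{\mathsf I}
\newcommand{\M}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\var}{var}

\begin{document}

\title{Directed polymer free energy fluctuations via a site insertion identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the directed polymer on up/right lattice paths in an arbitrary bounded i.i.d.\ environment, at an arbitrary positive temperature. For every tilt we determine the size of the fluctuations of the free energy and of the endpoint, up to a factor $n^{o(1)}$, in terms of the limiting free energy. The two exponents are at most $1/3$ and $2/3$ for almost every tilt, and at least $1/3$ and $2/3$ for almost every velocity. They equal these values on average over any interval of tilts, and in every direction of nondegenerate curvature. The main tool is an exact identity for the effect of inserting one site per time step along a competition interface.
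\end{abstract}

\maketitle

\section{Introduction and main results}

The free energy of Sepp\"al\"ainen's log-Gamma polymer \cite{Sep} fluctuates on the scale $n^{1/3}$. Borodin, Corwin and Remenik \cite{BCR} identified its Tracy--Widom limit, and \cite{KQ,BCD} extended this to all parameters. The proofs depend on the inverse-Gamma law of the weights, while the KPZ universality conjecture says that the conclusions do not. We study the exponents in this conjecture for a general law.

\begin{defn}
Let $w(t,x)$, $(t,x)\in\Z^2$, be i.i.d.\ nonconstant weights with values in $[1/b,b]$, for some $b>1$. A \emph{path} is a sequence $(X_t)$ with steps in $\{0,1\}$. For a \emph{tilt} $\theta\in\mathbb R$ put
\[
Z_n(x,y)=\sum_{X_0=x,\,X_n=y}\ \prod_{t=0}^{n-1}w(t,X_t),\qquad
F_n(\theta;x)=\log\sum_y e^{\theta(y-x)}Z_n(x,y).
\]
The \emph{polymer measure} $Q_n^\theta$ gives each path from $x$ a probability proportional to its term in $e^{F_n(\theta;x)}$. The default starting point is $x=0$. We write $F_n=F_n(\theta)=F_n(\theta;0)$, $P_n=\E F_n$ and $p(\theta)=\lim P_n(\theta)/n$.
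\end{defn}

This covers $w=e^{\beta\omega}$ for every bounded nonconstant $\omega$ and every $\beta\in(0,\infty)$. The map $(t,x)\mapsto(x+1,t-x+1)$ turns our paths into the up/right paths of \cite{BCR}. The function $p$ is convex, and its slopes tend to $0$ and $1$ at $\mp\infty$. Thus $\nu=p''$ is a probability measure.

For general weights at fixed temperature, Alexander and Zygouras \cite{AZ} proved concentration on the scale $\sqrt{n/\log n}$. The general lower bounds are of order $\sqrt{\log n}$ \cite{Piza,BC}, with small polynomial improvements under curvature assumptions \cite{NP,Piza}. The relation $\chi=2\xi-1$ between the two exponents is known under hypotheses that include their existence \cite{Ch,AD}. The Tracy--Widom law is known for general weights when $\beta\to0$ fast enough \cite{Ran}. The $n/\log n$ variance barrier has recently been passed for rotationally invariant first-passage percolation \cite{BSS,AB}.

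\begin{defn}
Let
\[
\delta_n(\theta)=\max\bigl\{\delta\in(0,1]:\ n\delta^2\,\nu\bigl((\theta-\delta,\theta+\delta)\bigr)\le1\bigr\},\qquad R_n(\theta)=1/\delta_n(\theta).
\]
An event holds \emph{with overwhelming probability} if, for each $M$, it fails with probability at most $n^{-M}$ for large $n$. We write $Y\prec y$ if, for each $\e>0$, $|Y|\le n^\e y$ with overwhelming probability. Probabilities and variances involving $X$ are taken over both the path and the environment.
\end{defn}

Note that $1\le R_n\le\sqrt n$, that $R_n$ is nondecreasing in $n$, and that $\delta_n$ is $1$-Lipschitz in $\theta$. If $\nu$ has a positive finite density at $\theta$, then $R_n(\theta)$ is of order $n^{1/3}$.

\begin{thm}\label{thm:main}
Uniformly for $\theta$ in compact sets and for subgradients $v$ of $p$ at $\theta$,
\begin{gather}
F_n(\theta)-np(\theta)\prec R_n(\theta),\qquad X_n-nv\prec R_n(\theta)^2,\label{eq:upper}\\
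\var F_n(\theta)=R_n(\theta)^2\,n^{o(1)},\qquad \var X_n=R_n(\theta)^4\,n^{o(1)}.\label{eq:exact}
\end{gather}
Moreover $R_n(\theta)\ge n^{1/4-o(1)}$.
\end{thm}

\begin{cor}\label{cor}
The function $p$ is strictly convex, and the following hold.
\begin{enumerate}
\item For almost every $\theta$, $\var F_n\le n^{2/3+o(1)}$ and $\var X_n\le n^{4/3+o(1)}$.
\item For almost every $v\in(0,1)$, at the tilt where $p$ has subgradient $v$, $\var F_n\ge n^{2/3-o(1)}$ and $\var X_n\ge n^{4/3-o(1)}$.
\item For every compact interval $I$ of positive length,
\[
\int_I(\var F_n)^{3/2}\,d\theta=n^{1+o(1)},\qquad\int_I(\var X_n)^{3/4}\,d\theta=n^{1+o(1)}.
\]
\end{enumerate}
\end{cor}

No assumption on the shape of $p$ has been made so far. In a direction of nondegenerate curvature both bounds apply, and they extend to the point-to-point free energy.

\begin{thm}\label{thm:p2p}
Suppose that $p(\theta+h)=p(\theta)+vh+\frac12\kappa h^2+o(h^2)$ with $\kappa>0$. Then $\var F_n=n^{2/3+o(1)}$ and $\var X_n=n^{4/3+o(1)}$. Furthermore
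\[
\log Z_n(0,\lfloor nv\rfloor)-n\bigl(p(\theta)-\theta v\bigr)\prec n^{1/3},\qquad
\var\log Z_n(0,\lfloor nv\rfloor)=n^{2/3+o(1)}.
\]
\end{thm}

These results are proved in Section \ref{sec:scaling} by a scaling analysis. Its input is the next theorem, which relates the increments of the free energy to the meeting of two polymers.

\begin{defn}
Put $D_\ell=F_n(\theta;\ell)-F_n(\theta;0)$ and $\sigma_n=\E|F_n-P_n|$. Let $\m_\ell$ be the probability, given the environment, that independent polymers from $0$ and $\ell$ occupy the same site at some time $t\le n$.
\end{defn}

Constants $c,C$ may change from line to line. They depend only on the law of $w$ and on a compact range for $\theta$. We write $\Lambda_n=\exp\{C(\log n)^{3/4}\}=n^{o(1)}$.

\begin{thm}\label{thm:key}
The following hold uniformly for $\theta$ in compact sets and integers $\ell\ge1$.
\begin{enumerate}
\item[(i)] For integers $k\ge1$ and $\ell\le n+1$, we have $\|D_\ell\|_{2k}^2\le C_k\Lambda_n\bigl(1+\sum_{j=1}^{\ell}(\E\m_j)^{1/k}\bigr)$.
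\item[(ii)] $\var D_\ell\ge c\sum_{j=1}^{\ell-1}\E\m_j-C$.
\item[(iii)] If $X_n-x_n\prec L$ for deterministic $x_n$ and $L\ge1$, then
\[
P_n''(\theta)\prec L\bigl(\sqrt\ell+(1+L/\ell)(1+\sigma_n)\bigr).
\]
\end{enumerate}
\end{thm}

Theorem \ref{thm:key} is proved in Section \ref{sec:surgery}. We move two sources apart, or together, by inserting or deleting one site per time step along the interface between them. On average these operations commute with the random walk kernel, so each step produces only a second order term. That term is comparable to the probability that two polymers first meet at this step. For deletion the comparison is obstructed by long straight segments of the path, which are treated in Section \ref{sec:straight}.

\begin{rem}
We do not prove the Tracy--Widom limit, and we do not treat unbounded weights or zero temperature. We also do not prove that $\nu$ has a positive density. Theorem \ref{thm:main} reduces the exponent conjecture at a given tilt to the statement $\nu((\theta-\delta,\theta+\delta))=\delta^{1+o(1)}$. Strict convexity of $p$ is equivalent to differentiability of the point-to-point limit shape. Differentiability was recently proved by other methods in first-passage \cite{OAI} and last-passage \cite{JRS} percolation.
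\end{rem}

Theorem \ref{thm:key} has two precedents. In solvable models, the variance of the free energy is given exactly by an exit point \cite{BCS,Sep}. For the KPZ equation, Gu and Quastel \cite{GQ} obtained a cancellation from Gaussian integration by parts and the exchange of two polymers after they meet. Their argument suggested ours. In the same spirit, Rassoul-Agha, Shen, Zhang and Zheng \cite{RSZZ} showed that the derivative of $\var D_\ell$ in the O'Connell--Yor polymer is a multiple of the meeting probability. Both works need Brownian weights and infinitesimal translations, and site insertion replaces these. The interface we use is the competition interface of \cite{FP}, in the positive temperature form of \cite{GRSY}.

\section{Scaling analysis: Proof of Theorems \ref{thm:main} and \ref{thm:p2p}}\label{sec:scaling}

We start with two standard lemmas. Write $F_n(\theta;t,x)$ for the free energy of $n$ steps started from $(t,x)$.

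\begin{lem}\label{lem:conc}
With constants depending only on $b$,
\[
\PP(|F_n-P_n|\ge u)\le2e^{-cu^2/n},\qquad 0\le np-P_n\le C\sqrt{n\log(n+1)}.
\]
\end{lem}

\begin{proof}
Changing one time layer changes $F_n$ by at most $2\log b$, so the first bound is the bounded differences inequality. Next,
\begin{equation}\label{eq:split}
F_{t+n}-F_t=\log\sum_{x=0}^tQ_t^\theta(X_t=x)\,e^{F_n(\theta;t,x)}.
\end{equation}
By Jensen's inequality $P_n$ is superadditive. Bounding the sum by its largest exponential gives $P_{2n}\le2P_n+C\sqrt{n\log(n+1)}$. Now sum over dyadic scales.
\end{proof}

\begin{lem}\label{lem:order}
If $x\le x'$ and $y\le y'$, then $Z_n(x,y)Z_n(x',y')\ge Z_n(x,y')Z_n(x',y)$. Polymers with the same tilt started from $x$ and $x'$ can be coupled so that they stay ordered. So can polymers from one point conditioned to end at $y$ and $y'$.
\end{lem}

\begin{proof}
Two paths cannot change order without meeting. For the inequality, exchange them at their first meeting. For the couplings, run the two Markov chains, forwards or backwards, so that they coalesce when they meet.
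\end{proof}

It follows that $\m_\ell$ is nonincreasing in $\ell$. It also follows that $D_\ell(\theta)+\theta\ell$ is nondecreasing in $\theta$. Since $\E D_\ell=0$,
\begin{equation}\label{eq:transfer}
\E|D_\ell(\theta)-D_\ell(\theta')|\le2\ell|\theta-\theta'|.
\end{equation}

Adding or removing a bounded number of layers of weights changes free energies by $O(1)$ and path probabilities by bounded factors. Up to such changes, the map $(t,x)\mapsto(n-t,-x)$ exchanges point-to-line and line-to-point polymers. We call this \emph{reversal}. All our variables are bounded by a power of $n$, so bounds of the form $\prec$ pass to moments.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Two polymers are exchangeable after they meet. Hence $\m_j$ is at most twice the probability that the polymer from $j$ ends weakly to the left of the polymer from $0$. By translation invariance, for any real $x$,
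\begin{equation}\label{eq:meet}
\E\m_j\le2\PP(|X_n-x|\ge j/2).
\end{equation}
For $\ell>n$ the two terms of $D_\ell$ are independent, so $\|F_n-P_n\|_{2k}\le\|D_{n+1}\|_{2k}$. Theorem \ref{thm:key}(i), used for all $k$, therefore gives $D_\ell\prec\sqrt\ell$ and, for $L\ge1$,
\begin{equation}\label{eq:XtoF}
X_n-x_n\prec L\quad\Longrightarrow\quad F_n-P_n\prec\sqrt L.
\end{equation}
In the other direction we have, for $\delta>0$, the Chernoff bound
\begin{equation}\label{eq:chernoff}
Q_n^\theta\bigl(\pm(X_n-x)\ge u\bigr)\le\exp\{F_n(\theta\pm\delta)-F_n(\theta)\mp\delta x-\delta u\}.
\end{equation}

\medskip\noindent{\bf Step 1: upper bounds.}
Suppose that $F_n-P_n\prec n^aR_n(\theta)$ locally uniformly in $\theta$, for some $a>0$. Lemma \ref{lem:conc} gives this for $a=1/2$. Applying \eqref{eq:split} to $n$ blocks of length $n$ gives
\[
P_{n^2}\le nP_n+n\,\E\max_{0\le x\le n^2}\bigl(F_n(\theta;x)-P_n\bigr).
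\]
Lemma \ref{lem:conc} at length $n^2$ then shows that $np-P_n\prec n^aR_n$. Thus $F_n-np\prec n^aR_n$.

Write $R=R_n(\theta)$ and take $\delta=1/(2R)$. The Lipschitz property and the definition of $R_n$ give
\begin{equation}\label{eq:window}
R_n(\theta\pm\delta)\le2R,\qquad n|p(\theta\pm\delta)-p(\theta)\mp\delta v|\le R.
\end{equation}
So \eqref{eq:chernoff} yields $X_n-nv\prec n^aR^2$, and \eqref{eq:XtoF} yields $F_n-P_n\prec n^{a/2}R$. We have halved $a$. Finitely many iterations make $a$ as small as we like, which proves \eqref{eq:upper} and the upper bounds in \eqref{eq:exact}.

\medskip\noindent{\bf Step 2: a first lower bound.}
We have $F_t-tp\prec R_n$ uniformly in $t\le n$. This is trivial for $t\le n^\e$ and follows from Step 1 otherwise. Now
\[
Q_n^\theta(X_t=x)\le e^{2\Xi}\,Q_t^\theta(X_t=x),\qquad \Xi=\max_{0\le y\le t}|F_{n-t}(\theta;t,y)-(n-t)p|\prec R.
\]
By \eqref{eq:chernoff} at length $t$ and \eqref{eq:window}, it follows that $X_t-tv\prec R^2$ under $Q_n^\theta$.

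We finish as in \cite{NP}. The derivative of $F_n$ in $\log w(t,x)$ is $Q_n^\theta(X_t=x)$, and this changes by a bounded factor as $w(t,x)$ varies. By orthogonality and the Cauchy--Schwarz inequality,
\[
\var F_n\ge\sum_{t,x}\var\E[F_n\mid w(t,x)]\ge c\sum_{t<n}\sum_x\PP(X_t=x)^2\ge n^{1-o(1)}R^{-2}.
\]
Since $\var F_n\prec R^2$, we get $R\ge n^{1/4-o(1)}$.

\medskip\noindent{\bf Step 3: sharp lower bounds.}
Fix $\e\in(0,1/200)$, and put $R_0=R_n(\theta)$ and $\ell=\lfloor n^{-40\e}R_0^2\rfloor$. We show that for large $n$,
\begin{equation}\label{eq:incr}
\E|D_\ell(\theta)|\ge n^{-17\e}\sqrt\ell.
\end{equation}

Start from $\theta'=\theta$. As long as some point within distance $n^\e/R_n(\theta')$ of $\theta'$ has more than twice the value of $R_n$, move $\theta'$ there. Since $R_n\le\sqrt n$, this stops at a point $\theta_1$, and $|\theta_1-\theta|\le2n^\e/R_0$. Put $R=R_n(\theta_1)\ge R_0$ and $h=n^\e/R$. Then $R_n\le2R$ on $[\theta_1-h,\theta_1+h]$.

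As $R>1$, the closed interval of radius $1/R$ about $\theta_1$ has $\nu$-measure at least $R^2/n$. Hence
\[
n\bigl(p(\theta_1+h)+p(\theta_1-h)-2p(\theta_1)\bigr)\ge(h-1/R)R^2\ge\tfrac12hR^2=\tfrac12n^\e R.
\]
Replacing $np$ by $P_n$ causes an error $\prec R$. So some $\theta_2\in[\theta_1-h,\theta_1+h]$ has $P_n''(\theta_2)\ge\frac14n^{-\e}R^3$.

We now work at $\theta_2$. Theorem \ref{thm:key}(iii), with $L=R^2$ and the integer $\lceil n^{-4\e}R^2\rceil$, gives
\[
n^{-\e}R^3\prec n^{-2\e}R^3+n^{4\e}R^2(1+\sigma_n).
\]
Therefore $\sigma_n\ge n^{-6\e}R$. By Theorem \ref{thm:key}(i) with $k=1$, it follows that $\sum_j\E\m_j\ge n^{-13\e}R^2$. The terms with $j>n^\e R^2$ contribute $o(1)$, by \eqref{eq:meet}. Since $\E\m_j$ is nonincreasing, we get $\sum_{j<\ell}\E\m_j\ge cn^{-14\e}\ell$.

Theorem \ref{thm:key}(ii) now gives $\var D_\ell\ge n^{-15\e}\ell$. Together with $D_\ell\prec\sqrt\ell$, this implies $\E|D_\ell(\theta_2)|\ge\frac12n^{-16\e}\sqrt\ell$. Finally $|\theta_2-\theta|\le3n^\e/R_0$. So by \eqref{eq:transfer}, passing from $\theta_2$ to $\theta$ costs at most $6n^{-19\e}\sqrt\ell$. This proves \eqref{eq:incr}.

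Since $\E|D_\ell|\le2\sigma_n$ and $\e$ is arbitrary, $\var F_n\ge R_0^2n^{-o(1)}$. By Theorem \ref{thm:key}(i) and \eqref{eq:meet}, we also have $\var F_n\le C\Lambda_n(1+\E|X_n-\E X_n|)$. This gives the lower bound for $\var X_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $p$ were affine near $\theta$, then $R_n(\theta)$ would be bounded. So $p$ is strictly convex.

For almost every $\theta$ we have $\nu((\theta-\delta,\theta+\delta))\le C\delta$ for small $\delta$, so $R_n\le Cn^{1/3}$. This gives (1). The monotone map from $v$ to its tilt $\theta$ has a finite derivative for almost every $v$. At such $v$ we have $\nu((\theta-\delta,\theta+\delta))\ge c\delta$ for small $\delta$, so $R_n\ge cn^{1/3}$. This gives (2).

For (3), write $\delta=\delta_n(\theta)$, which tends to $0$ uniformly on $I$. Then
\[
\frac n\delta\,\nu\bigl((\theta-\delta,\theta+\delta)\bigr)\le R_n^3\le\frac n\delta\,\nu\bigl([\theta-\delta,\theta+\delta]\bigr).
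\]
Integrate over $I$ and use Fubini's theorem. For a fixed $\theta'$, the integral of $1/\delta_n(\theta)$ over $\{|\theta-\theta'|\le\delta_n(\theta)\}$ is at most $C\log n$, because $\delta_n(\theta)\ge\max(|\theta-\theta'|,n^{-1/2})$ there. For $\theta'$ in the middle half of $I$, the set $\{|\theta-\theta'|<\delta_n(\theta')/2\}$ contributes at least $2/3$, by the Lipschitz property. So $cn\le\int_IR_n^3\,d\theta\le Cn\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p2p}]
Here $R_n(\theta)$ is of order $n^{1/3}$, which gives the first assertion. Fix a small $\e>0$ and put $\delta=n^{-1/3+\e}$. Within distance $O(\delta)$ of $\theta$ we have $R_n=O(n^{1/3+\e/2})$, while $n\delta^2=n^{1/3+2\e}$. So for fixed $u\in\mathbb R$ and $n/3\le N\le n$, with overwhelming probability,
\begin{equation}\label{eq:taylor}
F_N(\theta+u\delta)=N\bigl(p(\theta)+vu\delta+\tfrac12\kappa u^2\delta^2\bigr)+o(n\delta^2).
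\end{equation}
By \eqref{eq:chernoff}, with $Q_N^{\theta+u\delta}$-probability at least $3/4$,
\begin{equation}\label{eq:loc}
X_N-X_0=N(v+\kappa u\delta)+o(n\delta).
\end{equation}
Both statements hold simultaneously for polynomially many starting points, and also after reversal. The estimates below hold with overwhelming probability.

Let $H_{t,t'}(x,y)$ be the point-to-point free energy from $(t,x)$ to $(t',y)$, plus $\theta(y-x)-(t'-t)p(\theta)$. Write $H=H_{0,n}$. By \eqref{eq:taylor}, $H(x,y)\le n\delta^2$.

Let $|z-nv|\le2n^{2/3}$. Taking $u=1$ in \eqref{eq:taylor} and \eqref{eq:loc}, we find $y\in(z,z+Cn\delta]$ with $H(0,y)\ge-Cn\delta^2$. Taking $u=-1$ for the reversed polymer from $z$, we find $x\in(0,Cn\delta]$ with $H(x,z)\ge-Cn\delta^2$. By Lemma \ref{lem:order},
\[
H(0,z)\ge H(0,y)+H(x,z)-H(x,y)\ge-Cn\delta^2.
\]
As $\e$ is arbitrary, $H(0,z)\prec n^{1/3}$.

For the lower bound we compare increments, as in \cite{CP}. Put $z=\lfloor nv\rfloor$, $N=\lfloor n/2\rfloor$ and $\ell=\lfloor N^{-40\e}R_N(\theta)^2\rfloor$. Consider the polymers with endpoints $(0,z)$, $(\ell,z)$ and $(\ell,z+\ell)$. Use $H_{N,n}\le n\delta^2$, the lower bound just proved, and \eqref{eq:taylor} with $u=\pm1$. For each of the three polymers they show that
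\[
Q\bigl(|X_N-Nv|\ge C_1n\delta\bigr)\le2e^{(C-C_1)n\delta^2}.
\]
So for a large constant $C_1$, each has $X_N$ in an interval $[x_-,x_+]$, with $x_\pm=Nv+O(n\delta)$, with probability at least $1/2$.

The function $\rho(x)=H_{0,N}(\ell,x)-H_{0,N}(0,x)$ is nondecreasing, by Lemma \ref{lem:order}. Hence
\[
\rho(x_-)-\log2\le H(\ell,z)-H(0,z)\le\rho(x_+)+\log2.
\]
Let $D(\cdot)$ denote $D_\ell(\cdot)$ at length $N$. For a large constant $u$, \eqref{eq:loc} puts the endpoints of the polymers with tilts $\theta\pm u\delta$ outside $[x_-,x_+]$, on opposite sides. Therefore
\[
D(\theta-u\delta)-u\delta\ell-\log4\le H(\ell,z)-H(0,z)\le D(\theta+u\delta)+u\delta\ell+\log4.
\]
By monotonicity $D(\theta)$ lies between the same two bounds, and their difference has mean $O(\delta\ell+1)$. So $H(\ell,z)-H(0,z)=D(\theta)+O(\delta\ell+1)$ in $L^1$.

By reversal, $H(\ell,z+\ell)-H(\ell,z)$ is equally close to a line-to-point increment $\widetilde D$. This increment is centered and depends only on the layers $t\ge N$, so it is independent of $D(\theta)$. Since $H(\ell,z+\ell)$ and $H(0,z)$ have the same law,
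\[
2\,\E|H(0,z)-\E H(0,z)|\ge\E|D(\theta)+\widetilde D|-C(\delta\ell+1)\ge\E|D(\theta)|-C(\delta\ell+1).
\]
Now $\delta\ell\le Cn^{-19\e}\sqrt\ell$. By \eqref{eq:incr}, the right hand side is at least $n^{1/3-38\e}$ for large $n$.
\end{proof}

\section{Insertion and deletion of sites: Proof of Theorem \ref{thm:key}}\label{sec:surgery}

We divide each step by $1+e^\theta$, which shifts free energies by constants. Put $q=1/(1+e^\theta)$, $r=1-q$, and
\[
Kf(x)=qf(x)+rf(x-1),\qquad K^*g(x)=qg(x)+rg(x+1).
\]
Write $w_t=w(t,\cdot)$ and $\ip fg=\sum_xf(x)g(x)$. Given a length $N$ and nonnegative initial and terminal weights $f_0$ and $g$, define
\[
f_{t+1}=K(w_tf_t),\qquad G_N=g,\qquad G_t=w_tK^*G_{t+1}.
\]
The partition function is $Z=\ip{f_t}{G_t}$, for any $t$. Here $f_t$ depends on the layers before $t$, and $G_t$ on the remaining layers.

\begin{defn}
Given $s_0\in\Z$, the \emph{interface} $(s_t)$ is defined recursively. Put
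\[
\alpha_t=r\,(w_tf_t)(s_t),\qquad\gamma_t=q\,(w_tf_t)(s_t+1),
\]
so that $f_{t+1}(s_t+1)=\alpha_t+\gamma_t$. Using an independent coin, set $s_{t+1}=s_t+1$ with probability $\alpha_t/(\alpha_t+\gamma_t)$, and $s_{t+1}=s_t$ otherwise. We read $0/0$ as $0$. We write $\PP_*,\E_*$ for averages over the coins alone.
\end{defn}

The pair $(f_t,s_t)$ is independent of the layers from $t$ on. Let $f_t^L$ and $f_t^R$ be the evolutions of $f_0\one_{\le s_0}$ and $f_0\one_{>s_0}$.

\begin{lem}\label{lem:first}
We have $\PP_*(s_t\ge x)f_t(x)=f_t^L(x)$. Moreover
\[
\phi_t:=\E_*\bigl[\alpha_t\gamma_t\,G_{t+1}(s_t+1)^2\bigr]/Z^2
\]
is the probability, given the environment, that two independent polymers $Y,X$ satisfy $Y_0\le s_0<X_0$ and meet for the first time at time $t+1$.
\end{lem}

\begin{proof}
The average of $f_{t+1}\one_{\le s_{t+1}}$ over the last coin is $K(w_tf_t\one_{\le s_t})$. The first claim follows by induction. It implies that
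\begin{equation}\label{eq:det}
\PP_*(s_t=x)f_t(x)f_t(x+1)=f_t^L(x)f_t^R(x+1)-f_t^L(x+1)f_t^R(x).
\end{equation}
Exchanging paths at their first meeting shows that the right hand side is the weight of the disjoint pairs which start on opposite sides and reach $x$ and $x+1$ at time $t$. Multiply by $qr\,w_t(x)w_t(x+1)G_{t+1}(x+1)^2$ and sum over $x$.
\end{proof}

The operator $\I_s$ inserts an empty site after $s$, and $\M_s$ merges the sites $s$ and $s+1$:
\[
\I_sf(x)=\begin{cases}f(x),&x\le s,\\0,&x=s+1,\\f(x-1),&x\ge s+2,\end{cases}\qquad
\M_sf(x)=\begin{cases}f(x),&x<s,\\f(s)+f(s+1),&x=s,\\f(x+1),&x>s.\end{cases}
\]

\begin{lem}\label{lem:commute}
The averages of $\I_{s_{t+1}}f_{t+1}$ and $\M_{s_{t+1}}f_{t+1}$ over the last coin are $K\I_{s_t}(w_tf_t)$ and $K\M_{s_t}(w_tf_t)$.
\end{lem}

\begin{proof}
Write $s,\alpha,\gamma$ for $s_t,\alpha_t,\gamma_t$. In each case the two functions can differ only at two sites.

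For $\I$ the sites are $(s+1,s+2)$. There $K\I_s(w_tf_t)$ equals $(\alpha,\gamma)$. The function $\I_{s_{t+1}}f_{t+1}$ equals $(\alpha+\gamma,0)$ if the interface moves, and $(0,\alpha+\gamma)$ if it stays.

For $\M$ the sites are $(s,s+1)$. After subtracting $(f_{t+1}(s),f_{t+1}(s+2))$, the corresponding values are $(\gamma,\alpha)$, $(0,\alpha+\gamma)$ and $(\alpha+\gamma,0)$.
\end{proof}

Suppose a random variable takes the positive values $y_1,y_2$ with probabilities $\pi,1-\pi$. We call $J=\log(\pi y_1+(1-\pi)y_2)-\pi\log y_1-(1-\pi)\log y_2$ its \emph{Jensen gap}. By Taylor's theorem,
\begin{equation}\label{eq:gap}
\frac{\pi(1-\pi)(y_1-y_2)^2}{2\max(y_1,y_2)^2}\le J\le\frac{\pi(1-\pi)(y_1-y_2)^2}{2\min(y_1,y_2)^2}.
\end{equation}

\begin{prop}[Insertion identity]\label{prop:insert}
Assume that $\ip{\I_{s_t}f_t}{G_t}$ is always positive and finite. Let $J_t$ be the Jensen gap of $\ip{\I_{s_{t+1}}f_{t+1}}{G_{t+1}}$ with respect to the last coin. Then
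\[
\E\log\ip{\I_{s_0}f_0}{G_0}-\E\log\ip{\I_{s_N}f_N}{g}=\sum_{t=0}^{N-1}\E J_t\ \ge\ c\sum_{t=0}^{N-2}\E\phi_t^+,
\]
where $\phi_t^+$ is $\phi_t$ for length $N+1$ and the same $f_0,s_0,g$.
\end{prop}

\begin{proof}
Given $(f_t,s_t)$, the functions $w_t\I_{s_t}f_t$ and $\I_{s_t}(w_tf_t)$ have the same law. Hence
\[
\E\log\ip{\I_{s_t}f_t}{G_t}=\E\log\ip{K\I_{s_t}(w_tf_t)}{G_{t+1}}.
\]
The identity follows from Lemma \ref{lem:commute}.

Write $G=G_{t+1}$ and $s=s_t$. Both possible values of $\ip{\I_{s_{t+1}}f_{t+1}}G$ are at most $\sum_xf_{t+1}(x)(G(x)+G(x+1))$. So \eqref{eq:gap} gives
\[
J_t\ge c\,\alpha_t\gamma_t\,\bigl(G(s+1)-G(s+2)\bigr)^2/\ip{f_{t+1}}{K^*G}^2.
\]
For $t\le N-2$, the values $G(s+1)$ and $G(s+2)$ contain two independent weights $w',w''$ as factors. Averaging over these changes the denominator by a bounded factor, and $\E(w'g_1-w''g_2)^2\ge\var(w)(g_1^2+g_2^2)$ for constants $g_1,g_2$. We may therefore replace the squared difference by $cK^*G(s+1)^2$. Multiplying $K^*G$ by a fresh layer of weights costs another bounded factor. The result has the law of $G_{t+1}$ for length $N+1$.
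\end{proof}

For deletion we take $N=n$ and $g\equiv1$. We need the following estimate, which is proved in Section \ref{sec:straight}.

\begin{lem}\label{lem:swap}
Let $t<n$, and let $f\ge0$ be deterministic and finitely supported, with $a=f(s)+f(s+1)>0$. Put $\tilde f=f+a\one_{\{s,s+1\}}$. For each $M>0$,
\[
\E\,\frac{G_t(s)^2+G_t(s+1)^2}{\ip{\tilde f}{G_t}^2}\le\Lambda_n\,\E\,\frac{G_{t+1}(s+1)^2}{\ip f{G_t}^2}+\frac{C_Mn^{-M}}{a^2}.
\]
\end{lem}

\begin{prop}[Deletion inequality]\label{prop:delete}
Let $f_0\neq0$ be finitely supported, and put $A_t=f_t(s_t)$, $B_t=f_t(s_t+1)$. For each $M>0$,
\[
\E\log\ip{f_0}{G_0}-\E\log\ip{\M_{s_0}f_0}{G_0}\le\Lambda_n\sum_{t<n}\E\phi_t+C_Mn^{-M}\sum_{t<n}\E\frac{A_tB_t}{(A_t+B_t)^2}.
\]
\end{prop}

\begin{proof}
Put $U_t=\E\log\ip{\M_{s_t}f_t}{G_t}$. Merging preserves total mass, so the left hand side is $U_n-U_0$. Fix $t$, drop it from $s,A,B,f$, and put $H=K^*G_{t+1}$. By Lemma \ref{lem:commute} and Jensen's inequality,
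\[
U_{t+1}\le\E\log\ip{\M_s(w_tf)}H,\qquad\text{while}\qquad U_t=\E\log\ip{w_t\M_sf}H.
\]
The function $\M_s(w_tf)$ takes the value $Aw_t(s)+Bw_t(s+1)$ at $s$. Replace this value by $(A+B)w_t(s)$ with probability $A/(A+B)$, and by $(A+B)w_t(s+1)$ otherwise. This preserves the conditional mean and produces a function with the law of $w_t\M_sf$. So \eqref{eq:gap} gives
\[
U_{t+1}-U_t\le C\,\E\bigl[AB\,H(s)^2/\ip{\M_sf}H^2\bigr].
\]
From the definitions, $K\M_sf\ge\frac12\min(q,r)\tilde f$ pointwise, where $\tilde f=f+(A+B)\one_{\{s,s+1\}}$. Hence
\[
U_{t+1}-U_t\le C\,\E\Bigl[AB\,\frac{G_{t+1}(s)^2+G_{t+1}(s+1)^2}{\ip{\tilde f}{G_{t+1}}^2}\Bigr].
\]
The function $G_{t+1}$ has the law of $G_t$ for length $n-1$, and the latter is within a factor $b$ of $G_t$ for length $n$. All of these are independent of $(f,s)$. So we may replace $G_{t+1}$ by $G_t$. Now apply Lemma \ref{lem:swap} conditionally on $(f,s)$, and use $AB\le C\alpha_t\gamma_t$.
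\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $\zeta$ be an independent variable with the logistic density $\psi(u)=e^u/(1+e^u)^2$. Put $Y_\ell=D_\ell+\zeta$ and
\[
\Psi_\ell(y)=\E\log(1+e^{y+D_\ell})=\E(Y_\ell+y)_+.
\]
The $Y_\ell$ are centered. So for a convex polynomial $\varphi$,
\begin{equation}\label{eq:peacock}
\E\varphi(Y_\ell)-\E\varphi(Y_{\ell-1})=\int\varphi''(-y)\bigl(\Psi_\ell(y)-\Psi_{\ell-1}(y)\bigr)\,dy.
\end{equation}
For parts (i) and (ii) we take $g\equiv1$, $s_0=0$ and $f_0=\one_{\{0\}}+e^y\one_{\{\ell\}}$. Then $\M_0$ and $\I_0$ move the second source to $\ell-1$ and $\ell+1$. By Lemma \ref{lem:first}, at length $n$ we have $\sum_t\phi_t=\psi(y+D_\ell)\m_\ell$.

\medskip\noindent{\bf Part (i).}
Use Proposition \ref{prop:delete} in \eqref{eq:peacock} with $\varphi(u)=u^{2k}$. By \eqref{eq:det},
\[
\E_*\frac{A_tB_t}{(A_t+B_t)^2}\le\sum_x\frac{f_t^L(x)f_t^R(x+1)}{(f_t^L(x)+f_t^R(x+1))^2}.
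\]
At most $n$ terms are nonzero. Each has the form $\psi(y+O(n))$, with a shift independent of $y$. The integral of the error term is thus at most $1/n$ when $M$ is large, up to a constant. We obtain
\[
\E Y_\ell^{2k}-\E Y_{\ell-1}^{2k}\le C_k\Lambda_n\,\E\bigl[Y_\ell^{2k-2}\m_\ell\bigr]+C_k/n.
\]
Sum in $\ell$ and apply H\"older's inequality. The number $\mathcal Y=\max_{j\le\ell}\|Y_j\|_{2k}$ then satisfies
\[
\mathcal Y^{2k}\le C_k+C_k\Lambda_n\mathcal Y^{2k-2}\sum_{j\le\ell}(\E\m_j)^{1/k}.
\]
Since $\|D_\ell\|_{2k}\le\mathcal Y$, this proves (i).

\medskip\noindent{\bf Part (ii).}
Use Proposition \ref{prop:insert} with $N=n+1$, and \eqref{eq:peacock} with $\varphi(u)=u^2$. At length $n+1$, the difference $\var D_{\ell+1}-\var D_\ell$ is at least $c$ times the probability that polymers of length $n+2$ from $0$ and $\ell$ meet by time $n$. That probability is at least $c\,\E\m_\ell$. Sum in $\ell$ and remove the last layer, which changes $D_\ell$ by $O(1)$.

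\medskip\noindent{\bf Part (iii).}
Take $N=n-2$, $f_0\equiv1$, $s_0=0$ and $g=K^*\one_{\{u\}}$, so that $\ip fg=Kf(u)$. The positivity assumption holds, since $\I_{s_t}f_t$ has one zero and $G_t$ has at least two nonzero values. As $\I_0f_0\le f_0$, Proposition \ref{prop:insert} gives
\begin{equation}\label{eq:virial}
c\sum_{t=0}^{n-4}\E\phi_t^+\le\E\bigl[\log Kf_N(u)-\log K\I_{s_N}f_N(u)\bigr].
\end{equation}
Here $\phi_t^+$ refers to the polymer $Q_u$ from the line $t=0$ to the point $(n,u)$, with the weights of layer $n-1$ set to $1$. Two samples from $Q_u$ meet by time $n$. Therefore
\[
\sum_{t=0}^{n-1}\phi_t^+=Q_u(X_0\le0)\,Q_u(X_0\ge1).
\]
Each of the three terms missing from \eqref{eq:virial} is at most $\PP_*(u-2\le s_t+1\le u)$, and the sum of this over $u$ is $3$.

Sum \eqref{eq:virial} over $0\le u\le n+2$. By translation invariance the left hand side is at least $c\,\E|X_0-X_0'|-C$, where $X,X'$ are independent samples from $Q_0$ in the same environment. The right hand side telescopes. With $s=s_N$, it equals
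\[
\E\bigl[\log Kf_N(s+1)+\log Kf_N(n+2)-\log(rf_N(s))-\log(qf_N(s+1))\bigr].
\]
Put $h(x)=\log f_N(x)-P_n+n\log(1+e^\theta)$. By reversal, $h$ is within $O(1)$ of a process with the law of $(F_n(\theta;-x)-P_n)_x$. So $\E|h(x)|\le\sigma_n+C$, and part (i) gives $h(x)-h(y)\prec\sqrt{|x-y|}$ for $x\neq y$. Also by reversal,
\[
\E|X_n-X_n'|\le C\bigl(1+\sigma_n+\E|h(s)|+\E|h(s+1)|\bigr),
\]
where $X,X'$ are now independent samples from $Q_n^\theta$ in the same environment.

By Lemma \ref{lem:first}, $\PP(s_N\ge x)$ is the probability that the line-to-point polymer ending at $(N,x)$ has displacement at least $x$. Hence $s_N-x_n\prec L$. Cover the interval of radius $n^\e L+1$ about $x_n$ by a grid of spacing $\ell$. On this interval, bound $|h|$ by the sum of its values on the grid plus the largest increment over distances at most $\ell$. This gives
\[
\E|X_n-X_n'|\prec\sqrt\ell+(1+L/\ell)(1+\sigma_n).
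\]
Finally $P_n''=\frac12\E(X_n-X_n')^2\prec L\,(1+\E|X_n-X_n'|)$.
\end{proof}

\section{Straight segments: Proof of Lemma \ref{lem:swap}}\label{sec:straight}

We first show that a polymer rarely begins with a long straight segment. Put $k_n=\lceil(\log n)^{3/2}\rceil$, and let $\mathcal S$ be the event that the first $k_n$ steps all equal $1$.

\begin{lem}\label{lem:run}
With overwhelming probability, $Q_N^\theta(\mathcal S)\le1/2$ for all $k_n\le N\le n$. This holds uniformly for $\theta$ in compact sets.
\end{lem}

\begin{proof}
Let $\bar\omega$ and $\varsigma^2>0$ be the mean and variance of $\log w$. Martin \cite[Theorem 2.4]{Martin} proved that the last-passage time constant of these bounded weights in direction $(1,\alpha)$ is $\bar\omega+2\varsigma\sqrt\alpha+o(\sqrt\alpha)$ as $\alpha\downarrow0$.

Let $\hat g(\alpha)$ be the limiting point-to-point free energy per step when a fraction $\alpha$ of the steps equal $0$. The entropy of such paths is $O(\alpha\log(1/\alpha))$, so $\hat g$ has the same expansion. Superadditivity and concentration give $p(\lambda)=\lambda+\sup_\alpha(\hat g(\alpha)-\lambda\alpha)$. Therefore
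\[
p(\lambda)=\lambda+\bar\omega+(1+o(1))\,\varsigma^2/\lambda\qquad\text{as }\lambda\to\infty.
\]
Take a large constant $\lambda_0\ge\theta$, and put $\lambda_j=(51/50)^j\lambda_0$ and $j_*=\lceil4\log\log n\rceil$. For $j\le j_*$ and large $n$,
\[
\eta_j:=\frac{p(\lambda_j)+p(\lambda_{j+1})}2-p\Bigl(\frac{\lambda_j+\lambda_{j+1}}2\Bigr)\ge\frac c{\lambda_j}\ge(\log n)^{-1/8}.
\]
Put $N_0=N$ and $N_{j+1}=\lfloor\sqrt{N_jk_n}\rfloor$. Then $N_j\ge k_n$ and $\log(N_j/k_n)\le2^{-j}\log n$, so $N_{j_*}=k_n$.

Fix $M$. By Lemma \ref{lem:conc}, the following holds outside an event of probability $n^{-M}$. Every free energy of length $m\le n$, started in $[0,n]^2$, at a tilt $\lambda_j$ or $(\lambda_j+\lambda_{j+1})/2$ with $j\le j_*+1$, is within $C_M\sqrt{m\log n}$ of $mp$.

Let $v_j\le1$ be the slope of the chord of $p$ over $[\lambda_j,\lambda_{j+1}]$. Write $m=N_j$ and $m'=N_{j+1}$. Apply \eqref{eq:chernoff} at length $m'$ with the midpoint tilt. For the first probability below, remove the last $m-m'$ steps as in Step 2 of Section \ref{sec:scaling}. We find that both
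\[
Q_m^{\lambda_j}(X_{m'}\ge v_jm')\qquad\text{and}\qquad Q_{m'}^{\lambda_{j+1}}(X_{m'}\le v_jm')
\]
are at most $\exp\{4C_M\sqrt{m\log n}-\eta_jm'\}$. This is at most $1/n$ for large $n$, because $\eta_jm'\ge\frac12(\log n)^{5/8}\sqrt m$ and $m\ge k_n$.

By Lemma \ref{lem:order}, the probability of $\mathcal S$ given $X_{m'}=x$ is nondecreasing in $x$. It does not depend on the tilt or on the length. Hence
\[
Q_{N_j}^{\lambda_j}(\mathcal S)\le Q_{N_{j+1}}^{\lambda_{j+1}}(\mathcal S)+2/n.
\]
For the same reason $Q_N^\theta(\mathcal S)\le Q_N^{\lambda_0}(\mathcal S)$. At $j=j_*$ we have $m=m'=k_n$ and $\mathcal S\subset\{X_{m'}\ge v_jm'\}$. So $Q_N^\theta(\mathcal S)\le(2j_*+1)/n$.
\end{proof}

The other ingredient moves a favorable straight segment to the neighboring line. It is a block version of Pitman's transformation \cite{Pit}, which is known to preserve last-passage values \cite{DOV}. The block version only permutes weights, so it applies to every law.

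\begin{proof}[Proof of Lemma \ref{lem:swap}]
A reflection exchanges the two kinds of steps and the two sites $s,s+1$. So it suffices to treat the term $G_t(s+1)^2$.

Write $G_t(s+1)=\sum_{k=0}^{n-t}\Gamma_k$, where $\Gamma_k$ collects the paths whose initial run of steps $1$ has length exactly $k$. The last step carries no weight, so $\Gamma_{n-t}=(r/q)\Gamma_{n-t-1}$. By Lemma \ref{lem:run}, outside an event of probability $C_Mn^{-M}$,
\[
G_t(s+1)^2\le Ck_n\sum_{k<\min(k_n,\,n-t)}\Gamma_k^2.
\]
On the exceptional event we use $\ip{\tilde f}{G_t}\ge aG_t(s+1)$. It remains to show that for $k<n-t$,
\begin{equation}\label{eq:goal}
\E\frac{\Gamma_k^2}{\ip{\tilde f}{G_t}^2}\le Ce^{C\sqrt k}\,\E\frac{G_{t+1}(s+1)^2}{\ip f{G_t}^2}.
\end{equation}
The case $k=0$ is immediate, so let $k\ge1$.

\medskip\noindent{\bf Step 1: the exchange.}
For $1\le i\le k$ put
\[
u_i=\log w(t+i,s+1+i),\qquad v_i=\log w(t+i,s+i).
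\]
These are the weights on two adjacent lines, which together we call the \emph{strip}. Let $U,V$ be their partial sums, and put $S=U-V$ and $S^*_m=\max_{0\le i\le m}S_i$.

Cut $\{1,\dots,k\}$ into at most $\lceil\sqrt k\rceil$ consecutive blocks of length at most $\lceil\sqrt k\rceil$. We go through the blocks in order and exchange $u_i$ with $v_i$ throughout some of them. Let $T_m$ be the sum of $u_i-v_i$ over the exchanged indices $i\le m$. The rule is to exchange the block $(j,j']$ exactly when $S_{j'}>T_j$.

By induction, along the ends of the blocks, $T$ is nondecreasing and $T\ge S$. When a block is exchanged, $T_{j'}=T_j+S_{j'}-S_j\le S_{j'}+C\sqrt k$. Therefore
\begin{equation}\label{eq:track}
T_k\ge S_k,\qquad|T_m-S_m^*|\le C\sqrt k\quad(0\le m\le k).
\end{equation}
We mark quantities in the new environment by primes. Thus $U'=U-T$ and $V'=V+T$.

Each of the at most $2^{\lceil\sqrt k\rceil}$ exchange patterns preserves the law of the environment. So $\E\Phi'\le2^{\lceil\sqrt k\rceil}\E\Phi$ for every nonnegative function $\Phi$ of the environment. Hence \eqref{eq:goal} follows from the two bounds
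\begin{equation}\label{eq:two}
\Gamma_k\le CG'_{t+1}(s+1),\qquad\ip f{G_t'}\le Ce^{C\sqrt k}\ip{\tilde f}{G_t}.
\end{equation}

\medskip\noindent{\bf Step 2: the first bound.}
The quantity $\hat G=G_{t+k+1}(s+k+1)$ is unaffected by the exchange, and $\Gamma_k\le br^ke^{U_k}\hat G$. Following the $v$ line gives $G'_{t+1}(s+1)\ge r^ke^{V_k'}\hat G$. By \eqref{eq:track}, $V_k'\ge U_k$.

\medskip\noindent{\bf Step 3: the second bound.}
Paths that avoid the strip are unaffected. Any other path visits it for an interval of indices $(j,j']$. It uses the $u$ line on $(j,m]$ and the $v$ line on $(m,j']$, for some $j\le m\le j'$. In the old environment it collects there the sum
\[
W(m)=V_{j'}-U_j+S_m.
\]
Group the paths by $j$, $j'$ and their positions outside the strip. Within a group only $m$ varies, and the factors $q,r$ are the same.

We claim that
\[
S_m-2S_m^*+S_j^*+S_{j'}^*\le\max_{[j,j']}S.
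\]
If $S_{j'}^*=S_j^*$, the left hand side is $S_m$. Otherwise the right hand side is $S_{j'}^*$, and the claim follows from $S_m,S_j^*\le S_m^*$. By \eqref{eq:track}, we conclude that
\begin{equation}\label{eq:pitman}
W'(m)=V_{j'}-U_j+S_m-2T_m+T_j+T_{j'}\le\max_{[j,j']}W+C\sqrt k.
\end{equation}

There are three kinds of groups.
\begin{enumerate}
\item The path continues along the $u$ line at time $t+k+1$. Then $m=j'=k$ is forced, and $W'(k)=W(k)-(T_k-T_j)\le W(k)+C\sqrt k$.
\item The group is not of the first kind, and the path does not start at $(t,s)$. Then the allowed values of $m$ form a nonempty interval, obtained from $[j,j']$ by removing at most its endpoints. The maximum of $W$ over this interval is within $2\log b$ of the maximum in \eqref{eq:pitman}.
\item The path starts at $(t,s)$. Then $m=j=0$ is forced. Move the starting point to $(t,s+1)$. This gives a group of the second kind, and distinct groups have distinct images. The first weight and the first step change by bounded factors, and $f(s)\le\tilde f(s+1)$.
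\end{enumerate}
A group has at most $k+1$ paths. In each case its contribution to $\ip f{G_t'}$ is at most $Ce^{C\sqrt k}$ times the contribution of the corresponding group to $\ip{\tilde f}{G_t}$. Each group is used at most twice. This proves \eqref{eq:two}.

Summing \eqref{eq:goal} over $k<k_n$ produces the factor $\Lambda_n$ and completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AZ} K.~S. Alexander and N. Zygouras. Subgaussian concentration and rates of convergence in directed polymers. \emph{Electron. J. Probab.} 18, 2013.
\bibitem{AB} S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.
\bibitem{AD} A. Auffinger and M. Damron. The scaling relation $\chi=2\xi-1$ for directed polymers in a random environment. \emph{ALEA} 10, 2013.
\bibitem{BCS} M. Bal\'azs, E. Cator, and T. Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11, 2006.
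\bibitem{BCD} G. Barraquand, I. Corwin, and E. Dimitrov. Fluctuations of the log-gamma polymer free energy with general parameters and slopes. \emph{Probab. Theory Related Fields} 181, 2021.
\bibitem{BSS} R. Basu, V. Sidoravicius, and A. Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.
\bibitem{BC} E. Bates and S. Chatterjee. Fluctuation lower bounds in planar random growth models. arXiv:1810.03656.
\bibitem{BCR} A. Borodin, I. Corwin, and D. Remenik. Log-Gamma polymer free energy fluctuations via a Fredholm determinant identity. \emph{Comm. Math. Phys.} 324, 2013.
\bibitem{CP} E. Cator and L. Pimentel. On the local fluctuations of last-passage percolation models. \emph{Stochastic Process. Appl.} 125, 2015.
\bibitem{Ch} S. Chatterjee. The universal relation between scaling exponents in first-passage percolation. \emph{Ann. of Math.} 177, 2013.
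\bibitem{DOV} D. Dauvergne, J. Ortmann, and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229, 2022.
\bibitem{FP} P.~A. Ferrari and L. Pimentel. Competition interfaces and second class particles. \emph{Ann. Probab.} 33, 2005.
\bibitem{GRSY} N. Georgiou, F. Rassoul-Agha, T. Sepp\"al\"ainen, and A. Yilmaz. Ratios of partition functions for the log-gamma polymer. \emph{Ann. Probab.} 43, 2015.
\bibitem{GQ} Y. Gu and J. Quastel. Integration by parts and invariant measure for KPZ. arXiv:2409.08465.
\bibitem{JRS} C. Janjigian, F. Rassoul-Agha, and T. Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.
\bibitem{KQ} A. Krishnan and J. Quastel. Tracy--Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder. arXiv:1610.06975.
\bibitem{Martin} J.~B. Martin. Limiting shape for directed percolation models. \emph{Ann. Probab.} 32, 2004.
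\bibitem{NP} C. Newman and M. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23, 1995.
\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, 2026.
\bibitem{Pit} J. Pitman. One-dimensional Brownian motion and the three-dimensional Bessel process. \emph{Adv. Appl. Probab.} 7, 1975.
\bibitem{Piza} M. Piza. Directed polymers in a random environment: some results on fluctuations. \emph{J. Stat. Phys.} 89, 1997.
\bibitem{Ran} J. Ransford. Universality of directed polymers in the intermediate disorder regime. arXiv:2304.04871.
\bibitem{RSZZ} F. Rassoul-Agha, X. Shen, R. Zhang, and G. Zheng. Coalescence and fluctuations of O'Connell--Yor polymers via the free-energy correlation profile. arXiv:2609.02064.
\bibitem{Sep} T. Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. \emph{Ann. Probab.} 40, 2012.
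\end{thebibliography}

\end{document}
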